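\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\settle}{settle}
\DeclareMathOperator{\app}{app}
\DeclareMathOperator{\pack}{pack}
\DeclareMathOperator{\maj}{maj}

\title{Isomorphism Testing for Graphs Excluding\\ Finitely Many Induced Subgraphs}
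\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every finite set $\CF$ of graphs, the isomorphism problem for graphs with no induced subgraph in $\CF$ is solvable in polynomial time or is GI-complete. This confirms a conjecture of Schweitzer (STACS 2015). The dichotomy was known for one forbidden induced subgraph, for all but six cases of two forbidden induced subgraphs (Bonamy et al., Algorithmica, 2021), and for finitely many forbidden subgraphs (Otachi and Schweitzer, ISAAC 2013).

The dividing line is explicit. The problem is GI-complete if the class contains flipped crossings of one fixed shape and of every order, and it is solvable in polynomial time otherwise.
\end{abstract}

\section{Introduction}

The Graph Isomorphism Problem (GI) can be solved in quasipolynomial time \cite{Babai16}, but no polynomial-time algorithm for it is known. Its restrictions to natural graph classes tend to fall into two groups. Some admit polynomial-time algorithms, for example the classes of bounded degree \cite{Luks82}, of bounded rank-width \cite{GroheS15}, or with an excluded topological subgraph \cite{GroheM15,Neuen24}. Others, such as bipartite graphs and line graphs, are \emph{GI-complete}, which means that the general problem reduces to them in polynomial time \cite{BoothC79}.

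No such dichotomy holds for all hereditary classes: unless GI is in PTIME, there are even subgraph-closed classes of intermediate complexity \cite{OtachiS13}. These examples need infinitely many forbidden graphs. Call a graph \emph{$\CF$-free} if none of its induced subgraphs is isomorphic to a member of $\CF$. Schweitzer \cite{Schweitzer17} conjectured that, for \emph{finite} $\CF$, isomorphism of $\CF$-free graphs is always polynomial-time solvable or GI-complete.

The case $|\CF|=1$ is classical \cite{BoothC79}. The case $|\CF|=2$ was studied by Kratsch and Schweitzer \cite{KratschS17}, by Schweitzer \cite{Schweitzer17}, and by Bonamy et al.\ \cite{BonamyBDJPP21}, who left six cases open. Otachi and Schweitzer \cite{OtachiS13} proved the conjecture for classes given by finitely many forbidden subgraphs. For tournaments, Ra{\ss}mann and Schweitzer \cite{RassmannS26} recently obtained a polynomial-time test under bounded VC dimension, and Neuen \cite{Neuen26} extended this to every proper hereditary class. In this work we prove Schweitzer's conjecture.

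\begin{theorem}\label{thm:dichotomy}
For every finite set $\CF$ of graphs, the Graph Isomorphism Problem for $\CF$-free graphs is solvable in polynomial time or is GI-complete.
\end{theorem}

We also identify the source of hardness. A \emph{crossing} is obtained from $K_{n,n}$ by subdividing all edges equally often and possibly replacing the branch vertices on one or both sides by cliques. Its vertices are arranged in layers, and a \emph{flipped crossing} arises by complementing the edges within some layers and between some pairs of layers. A \emph{pattern} records all these choices except for $n$ (see Definition~\ref{def:pattern}). Flipped crossings are known as obstructions in the model theory of graphs \cite{DreierEMMPT24,DreierMT24}. We say that $\CF$ \emph{admits} a pattern if its flipped crossings are $\CF$-free for all $n$.

\begin{theorem}\label{thm:criterion}
Let $\CF$ be a finite set of graphs. If $\CF$ admits a pattern, then isomorphism of $\CF$-free graphs is GI-complete. Otherwise, it can be decided in polynomial time.
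\end{theorem}

The first statement is a routine reduction, close to the simple path encodings of \cite{Schweitzer17}. The contribution is the second statement. As an illustration, we deduce in Section~\ref{sec:algorithm} that the two triangle-free cases left open in \cite{BonamyBDJPP21} are solvable in polynomial time.

Our starting point is the central idea of Neuen's test for graphs excluding a topological subgraph \cite{Neuen24}, which builds on \cite{Ponomarenko89,GroheNW23}. There, the \emph{closure} of a vertex $v$ consists of all vertices that receive a unique color when $v$ is individualized and Color Refinement is alternated with splitting small color classes. The \emph{closure graph} has an arc from each vertex to each member of its closure. Neuen considers the strongly connected components without outgoing arcs, and he shows that two such components of the same color force a large topological clique. This yields an isomorphism-invariant \emph{initial set} on which group-theoretic algorithms are efficient.

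We follow this plan and show that two such components force a pattern. The argument in \cite{Neuen24} relies on sparsity and small separators, and neither is available here. We replace them by the following ingredients.
\begin{enumerate}[label=(\Alph*)]
\item If $\CF$ admits no pattern, then $\CF$-free graphs have bounded VC dimension. We split color classes along eigenspaces of small dimension, until every vertex is adjacent to almost all or to almost none of each color class.
\item We add vertices to the graph so that the majority neighborhood of every such class is the neighborhood of a vertex. Each closure then comes with a \emph{projection}, which sends a vertex to the majority vertex of its class. The enlarged graph is still $\CF$-free. We prove that alternating between two projections always leads to a common fixed point.
\item Copies of the graph can be glued along an arbitrary tree of projections without creating new small configurations. From two components of the closure graph, this builds flipped crossings of every order.
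\end{enumerate}
The crossings in (C) need not occur in the input graph. We only show that their small induced subgraphs are $\CF$-free, which suffices because $\CF$ is finite. The initial sets give an invariant recursive decomposition of the input graph. The interface between its parts may be arbitrarily large, so we combine partial solutions by an algorithm for sets of cosets in groups with restricted composition factors.

Section~\ref{sec:prelim} contains preliminaries and the hardness proof. The closure operator is defined in Section~\ref{sec:closure}, and the main technical theorem is proved in Section~\ref{sec:initial}. Section~\ref{sec:groups} provides the group-theoretic tools, and Section~\ref{sec:algorithm} gives the algorithm.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs}

Graphs are finite, simple and undirected unless stated otherwise, and $[n]\coloneqq\{1,\dots,n\}$. Given maps $q\colon V(G)\to Q$ and $f\colon Q^2\to\{0,1\}$ with $f$ symmetric, the \emph{flip of $G$ by $(q,f)$} is obtained by reversing the adjacency of all distinct $u,v$ with $f(q(u),q(v))=1$.

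A \emph{looped graph} is a pair $H=(W,A)$ where $A\colon W^2\to\{0,1\}$ is a symmetric matrix with arbitrary diagonal. It is \emph{$\CF$-free} if the graph obtained by ignoring the diagonal is $\CF$-free, and \emph{reduced} if the rows of $A$ are pairwise distinct. We also view rows as subsets of $W$, and write $\Delta(x,y)\coloneqq\{w\in W\mid A(x,w)\ne A(y,w)\}$.

For a partition $\CP$ of $W$, the class containing $x$ is denoted by $[x]_\CP$. We call $x$ a \emph{singleton} of $\CP$ if $[x]_\CP=\{x\}$, and \emph{free} otherwise. To \emph{individualize} $x$ is to split $\{x\}$ off its class. A \emph{sink component} of a directed graph is a strongly connected component that no arc leaves.

\subsection{Crossings}

\begin{definition}\label{def:pattern}
A \emph{pattern} $\Fp$ consists of an integer $r\ge4$, a left and a right \emph{end type} from $\{\text{star},\text{clique}\}$, and a symmetric map $f\colon\{0,\dots,r+1\}^2\to\{0,1\}$.

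For a bipartite graph $B$ with sides $I,J$, the graph $C_\Fp(B)$ has a path $(e,1),\dots,(e,r)$ for every $e\in E(B)$, where $(e,p)$ lies in \emph{layer} $p$. If the left end type is star, then every $i\in I$ is added as a \emph{hub} in layer $0$, adjacent to all $(e,1)$ with $i\in e$. If it is clique, then for every $i\in I$ the vertices $(e,1)$ with $i\in e$ are made pairwise adjacent. The right end is treated in the same way, using $J$ and the layers $r$ and $r+1$. The graph $\widetilde C_\Fp(B)$ is the flip of $C_\Fp(B)$ by the layer map and $f$.

The set $\CF$ \emph{admits} $\Fp$ if $\widetilde C_\Fp(K_{n,n})$ is $\CF$-free for all $n$.
\end{definition}

\begin{lemma}\label{la:hard}
If $\CF$ admits a pattern $\Fp$, then isomorphism of $\CF$-free graphs is GI-complete.
\end{lemma}

\begin{proof}
We reduce from isomorphism of connected graphs with the same number $n\ge3$ of vertices. For such a graph $K$, let $B_K$ have the sides $V(K)\times[2]$ and $E(K)\times[5]$, where $(v,i)$ is adjacent to $(e,j)$ if $v\in e$. The degrees are at least $5$ on the first side and equal to $4$ on the second. Identifying vertices with equal neighborhoods gives the incidence graph of $K$. So $B_K$ determines $K$ up to isomorphism. Let $B$ consist of $N\coloneqq20n+5$ disjoint copies of $B_K$. We map $K$ to $\widetilde C_\Fp(B)$. This graph is an induced subgraph of some $\widetilde C_\Fp(K_{m,m})$ and hence $\CF$-free. It remains to recover $B$ from it.

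The graph $C_\Fp(B)$ has maximum degree at most $5n$, and each non-empty layer has at least $N$ vertices. Call two vertices similar if the rows of $f$ for their layers agree on all non-empty layers. In $\widetilde C_\Fp(B)$, the neighborhoods of similar vertices differ in at most $10n+2$ vertices, and those of other pairs differ in at least $N-10n-2=10n+3$ vertices. So the similarity classes can be recognized. The flip is constant on each pair of similarity classes, and it is $1$ exactly if the vertices of one class have more than $5n$ neighbors in the other. This recovers $C_\Fp(B)$. Contracting all edges that lie in triangles gives a subdivision of $B$. It determines $B$, whose minimum degree is $4$.
\end{proof}

\subsection{VC Dimension}

The \emph{VC dimension} of a family $\CS$ of subsets of a finite set $Z$ is the largest size of a set $S\subseteq Z$ such that every subset of $S$ is a \emph{trace} $S\cap R$ with $R\in\CS$.

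\begin{theorem}\label{thm:vc}
For all $d\ge1$ and $\delta>0$ there are integers $\app(d,\delta)$ and $\pack(d,\delta)$ such that the following holds whenever $\CS\subseteq2^Z$ has VC dimension at most $d$.
\begin{enumerate}[label=(\alph*)]
\item\label{vc:sauer} Each $S\subseteq Z$ has at most $(|S|+1)^d$ traces (Sauer--Shelah, see \cite{Matousek02}).
\item\label{vc:app} For every probability distribution $\mu$ on $Z$ there is a tuple of length $\app(d,\delta)$ over $Z$ such that, for all $R\in\CS$, the fraction of its entries in $R$ is within $\delta$ of $\mu(R)$ \cite{VapnikC71}.
\item\label{vc:pack} A subfamily of $\CS$ in which any two members differ in more than $\delta|Z|$ elements has size at most $\pack(d,\delta)$ \cite{Haussler95}.
\item\label{vc:orient} The graph on $\CS$ that joins sets differing in exactly one element has an orientation with all out-degrees at most $d$ \cite{HausslerLW94,Haussler95}.
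\end{enumerate}
\end{theorem}

\begin{lemma}\label{la:vc}
If $\CF$ admits no pattern, then there is a $d\geq 1$ such that the rows of every $\CF$-free looped graph have VC dimension at most $d$.
\end{lemma}

\begin{proof}
If both end types are star, then the even and the odd layers form a bipartition of $C_\Fp(B)$. Flipping within none, one or both of the sides gives bipartite, split or co-bipartite graphs. So the $\CF$-free graphs contain none of these three classes. In every hereditary class with this property, the closed neighborhoods have VC dimension at most some constant $d_0$ \cite{BousquetLLPT15}. Suppose that the rows of an $\CF$-free looped graph have all $2^m$ traces on a set $S$ of size $m$. At least $2^m-m$ of them come from vertices outside $S$, for which the diagonal is irrelevant. So $2^m-m\le(m+1)^{d_0}$, which bounds $m$.
\end{proof}

\subsection{Weisfeiler-Leman Algorithm}

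Fix $k\ge4$. Let $H=(W,A)$ be a looped graph and $\CP$ a partition of $W$. Give each class its own color and run the $k$-dimensional Weisfeiler-Leman algorithm ($k$-WL). It first colors each $\bar x\in W^k$ by the equalities, the values of $A$ and the vertex colors among its entries. In every round it adds to the color of $\bar x$ the multiset, over $w\in W$, of the $k$-tuples of colors of $\bar x[w/1],\dots,\bar x[w/k]$. Here, $\bar x[w/i]$ has its $i$-th entry replaced by $w$. The partition of $W^k$ no longer changes after $|W|^k$ rounds. We call its classes \emph{$\CP$-types}. Shorter tuples receive a type by repeating their last entry. The next fact follows from the description of types by counting logic with $k+1$ variables \cite{CaiFI92}.

\begin{fact}\label{fact:wl}
\begin{enumerate}[label=(\alph*)]
\item The type of a tuple determines the types of all tuples formed from its entries.
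\item If $\bar x$ has length less than $k$, then the number of $w$ for which $(\bar x,w)$ has a given type depends only on the type of $\bar x$.
\item If $\CQ$ refines $\CP$, then the $\CQ$-types refine the $\CP$-types.
\end{enumerate}
In particular, if a tuple is chosen uniformly from a type, then each of its subtuples is uniformly distributed in its own type.
\end{fact}

We call $\CP$ \emph{stable} if the $\CP$-types of single vertices are the classes of $\CP$. In this case, each submatrix $A[Y,Z]$ with $Y,Z\in\CP$ has constant row sums and constant column sums. Also, if $z$ is a singleton, then the $\CP$-type of $(z,y)$ depends only on $[y]_\CP$.

\section{Splitting Color Classes along Small Eigenspaces}\label{sec:closure}

From now on, we fix a finite set $\CF$ that admits no pattern. Let $s\ge2$ bound the number of vertices of the graphs in $\CF$, and let $d$ be given by Lemma~\ref{la:vc}. We define the constants
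\[
h\coloneqq7(d+1),\quad k\coloneqq s^2+h,\quad g\coloneqq\app(d,\tfrac14),\quad
\eps\coloneqq\frac1{100(s^4+h^2+g)},\quad t\coloneqq2\pack(d,\tfrac\eps4).
\]
The degrees of all polynomial bounds may depend on $\CF$.

A non-empty set or tuple $Y$ of vertices of a looped graph is \emph{$\delta$-unanimous} if, for every $w\in W$, the value $A(y,w)$ is the same for all but at most a $\delta$-fraction of the entries $y$ of $Y$. These are the good sets of Malliaris and Shelah \cite{MalliarisS14}.

\subsection{Adding Majority Vertices}

We first make the majority rows of unanimous sets available as vertices. A related saturation under majority votes is studied in \cite{MalliarisMM25}. We need a version that has polynomial size and preserves $\CF$-freeness.

\begin{lemma}\label{la:completion}
Given an $\CF$-free graph $G$, one can compute in polynomial time, and in an isomorphism-invariant way, a reduced $\CF$-free looped graph $H=(W,A)$ and a map $\rho\colon V(G)\to W$ with image $W_0$ such that
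\begin{enumerate}[label=(\alph*)]
\item $A(\rho(u),\rho(v))=1$ if and only if $uv\in E(G)$,
\item\label{comp:real} any two rows of $A$ differ in a column from $W_0$, and
\item\label{comp:maj} for every $\eps$-unanimous set $Y\subseteq W$ there is a unique vertex $\maj(Y)\in W$ whose row is the entrywise majority of the rows of $Y$.
\end{enumerate}
\end{lemma}

We call $H$ the \emph{completion} of $G$.

\begin{proof}
Let $(W_0,A)$ arise from $G$ by identifying vertices with equal open neighborhoods, and let $\rho$ be the quotient map. We construct reduced $\CF$-free looped graphs on $W_0\subseteq W_1\subseteq\dots$, each extending the previous matrix. At stage $j$ we maintain the following property.
\begin{enumerate}[label=($*$)]
\item For all $i\in[j]$ and $w\in W_i\setminus W_{i-1}$ there are $w_1,\dots,w_g\in W_{i-1}$ such that, for all $x\in W_j$, the value $A(x,w)$ is the strict majority of $A(x,w_1),\dots,A(x,w_g)$.
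\end{enumerate}
By ($*$), a row is determined by its restriction to $W_0$. This gives \ref{comp:real}, and $|W_j|\le(|W_0|+1)^d$ by Theorem~\ref{thm:vc}\ref{vc:sauer}.

Let $\eta\coloneqq2\eps$, and let $T$ be the set of $\eta$-unanimous tuples of length $\app(d,\eps)$ over $W_j$. We regard $W_j$ as the set of constant tuples. Let $Y,Z\in T$. Let $\mu$ be the fraction of rows of $A[Y,Z]$ with majority $1$, and $\nu$ the fraction of its columns with majority $0$. Counting the zeros and ones in the intersection of these rows and columns gives $\mu\nu\le\eta\mu+\eta\nu$. So $\min(\mu,\nu)\le2\eta$, and all but a $3\eta$-fraction of the entries of $A[Y,Z]$ are equal. Let $A(Y,Z)$ be their value. This extends $A$ to a symmetric matrix on $T$.

On any set of fewer than $1/\eta$ columns from $W_j$, the row of $Y\in T$ agrees with the row of some entry of $Y$, by the union bound. Applied to $g+1$ columns, this shows that the identities in ($*$) hold for all $x\in T$. Applied to $d+1$ columns, it shows that the rows of $T$, restricted to $W_j$, have VC dimension at most $d$. Now let $Z\in T$. For every $Y\in T$, at most a fraction $3\eta/(1-\eta)\le4\eta$ of the entries $z$ of $Z$ satisfy $A(Y,z)\ne A(Y,Z)$. Since $4\eta+\frac14<\frac12$, Theorem~\ref{thm:vc}\ref{vc:app} provides $w_1,\dots,w_g\in W_j$ such that $A(Y,Z)$ is the strict majority of $A(Y,w_1),\dots,A(Y,w_g)$ for all $Y\in T$.

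Let $W_{j+1}$ arise from $T$ by identifying elements with equal rows. It contains $W_j$, it is reduced, and it satisfies ($*$). To see that it is $\CF$-free, take at most $s$ tuples with pairwise distinct rows, and for each pair a column from $W_0$ in which they differ. Choose one entry from each tuple, uniformly and independently. With probability at least $1-\binom s2(3\eta+2\eta)>0$, every pair of chosen entries has the same adjacency as its tuples and still differs in its column. So the tuples induce a graph that also occurs in $W_j$.

We stop when $W_{j+1}=W_j$, which happens after polynomially many stages, and set $W\coloneqq W_j$. If $Y\subseteq W$ is $\eps$-unanimous, then Theorem~\ref{thm:vc}\ref{vc:app} gives a tuple in $T$ with the same majority row. This proves \ref{comp:maj}.
\end{proof}

\subsection{Settled Partitions}

Let $H=(W,A)$ be a completion. A partition of $W$ is \emph{settled} if it is stable and all its classes are $\eps$-unanimous. Given a stable partition, call a pair $(Y,Z)$ of classes \emph{mixed} if the fraction $\theta$ of ones in $A[Y,Z]$ satisfies $\eps<\theta<1-\eps$. We allow $Y=Z$. A stable partition is settled if and only if it has no mixed pair.

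We split mixed pairs spectrally. The use of small eigenspaces in isomorphism testing goes back to \cite{BabaiGM82}, and spectral and geometric methods also appear in \cite{Neuen26}.

\begin{lemma}\label{la:spectral}
Let $(Y,Z)$ be a mixed pair, and let $B$ arise from $A[Y,Z]$ by subtracting $\theta$ from every entry. Let $\Pi$ be the orthogonal projection of $\mathbb R^Y$ onto the eigenspace of the largest eigenvalue $\lambda$ of $BB^{\top}$. Then $\Pi$ has rank at most $t$, and its columns are not all equal.
\end{lemma}

\begin{proof}
Let $\kappa\coloneqq\theta(1-\theta)\ge\eps/2$. Two rows of $B$ that differ in $j$ positions have inner product $\kappa|Z|-j/2$. Consider a maximal family of rows that pairwise differ in more than $\eps|Z|/4$ positions. It has at most $t/2$ members by Theorem~\ref{thm:vc}\ref{vc:pack}. So there is a set $Y'$ of at least $2|Y|/t$ rows that pairwise differ in at most $\eps|Z|/2\le\kappa|Z|$ positions. The Rayleigh quotient of its indicator vector gives $\lambda\ge|Y'|\kappa|Z|/2\ge\kappa|Y||Z|/t$. Since $BB^{\top}$ is positive semidefinite with trace $\kappa|Y||Z|$, the multiplicity of $\lambda$ is at most $t$.

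The columns of $B$ have sum zero, so $\Pi$ annihilates the all-ones vector. As $\Pi\ne0$, its columns are not all equal.
\end{proof}

The \emph{fibers} of $(Y,Z)$ are the maximal subsets of $Y$ with equal columns in $\Pi$. Thus they correspond to distinct vectors in a Euclidean space of dimension at most $t$, and the inner products of these vectors are entries of $\Pi$. The entries lie in $\mathbb Q(\lambda)$. They can be computed and compared exactly in polynomial time, by factoring the characteristic polynomial \cite{LenstraLL82} and using standard arithmetic with real algebraic numbers.

\begin{definition}
For a partition $\CP$ of $W$, the partition $\settle(\CP)$ is obtained by repeating the following two steps until nothing changes.
\begin{enumerate}
\item Replace the partition by the types of single vertices computed by $k$-WL.
\item Refine the partition by the fibers of all mixed pairs simultaneously.
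\end{enumerate}
For $X\subseteq W$, let $\CP^X$ be the result of individualizing all vertices of $X$ and applying $\settle$. We write $\CP^a$ for $\CP^{\{a\}}$. The \emph{closure} $\cl_\CP(a)$ is the set of singletons of $\CP^a$.
\end{definition}

By Lemma~\ref{la:spectral}, $\settle(\CP)$ is a settled refinement of $\CP$. It is computed in polynomial time and is isomorphism-invariant. No order on the classes of $\CP$ is involved.

\subsection{Projections}

The \emph{projection} of a settled partition $\CP$ is the map $\pi_\CP\colon W\to W$ with $x\mapsto\maj([x]_\CP)$. We compose projections from right to left.

\begin{lemma}\label{la:proj}
Let $\CP$ be settled and $\pi\coloneqq\pi_\CP$.
\begin{enumerate}[label=(\alph*)]
\item\label{proj:adj} $A(\pi x,y)=A(x,\pi y)$, and this value depends only on $[x]_\CP$ and $[y]_\CP$.
\item\label{proj:fix} The image of $\pi$, the set of fixed points of $\pi$, and the set of singletons of $\CP$ coincide.
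\item\label{proj:abs} If $\CQ$ is a settled refinement of $\CP$, then $\pi_\CQ\pi=\pi\pi_\CQ=\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By stability, both sides in \ref{proj:adj} equal the majority value in $A[[x]_\CP,[y]_\CP]$. In particular, the row of $\pi x$ is constant on each class. By stability again, all vertices in the class of $\pi x$ have this row. Since $H$ is reduced, $\pi x$ is a singleton. Singletons are clearly fixed, which proves \ref{proj:fix}. Singletons of $\CP$ are singletons of $\CQ$, so $\pi_\CQ\pi=\pi$. Finally, $A(\pi\pi_\CQ x,y)=A(x,\pi_\CQ\pi y)=A(\pi x,y)$ for all $y$, so $\pi\pi_\CQ x=\pi x$.
\end{proof}

We define $q_\CP(v)\coloneqq[\rho(v)]_\CP$ for $v\in V(G)$, and $f_\CP([x]_\CP,[y]_\CP)\coloneqq A(\pi_\CP x,y)$. Let $G^\CP$ be the flip of $G$ by $(q_\CP,f_\CP)$. As in \cite{Goldberg83,GroheN23}, we want to recurse on the connected components of such a flip. The difficulty is to make progress when $G^\CP$ is connected.

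\section{Finding the Initial Set}\label{sec:initial}

Let $G$ be an $\CF$-free graph with at least two vertices, let $H=(W,A)$ be its completion, and let $\CP$ be a settled partition of $W$. Following \cite{Neuen24}, we define the \emph{closure graph} of $\CP$. Its vertices are the free vertices of $\CP$, and it has an arc $(a,b)$ whenever $b\in\cl_\CP(a)$. Our main technical result is the following.

\begin{theorem}\label{thm:initial}
If $G^\CP$ is connected, then all vertices of $W_0$ are free, and the closure graph of $\CP$ has exactly one sink component.
\end{theorem}

We call this component the \emph{initial set} of $\CP$. It is reachable from every free vertex. We first state the consequence that the algorithm uses.

\begin{corollary}\label{cor:flip}
Given an $\CF$-free graph $G$ with at least two vertices, one can compute in polynomial time, and in an isomorphism-invariant way, a set $Q_G$, a map $q_G\colon V(G)\to Q_G$ and a symmetric map $f_G\colon Q_G^2\to\{0,1\}$ such that the flip of $G$ by $(q_G,f_G)$ is disconnected.
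\end{corollary}

\begin{proof}
Let $\CP_0\coloneqq\settle(\{W\})$. While $G^{\CP_i}$ is connected, let $X_i$ be the initial set of $\CP_i$ and put $\CP_{i+1}\coloneqq\CP_i^{X_i}$. Each step increases the number of singletons. For the last partition $\CP$, output $Q_G\coloneqq\CP$, $q_G\coloneqq q_\CP$ and $f_G\coloneqq f_\CP$.
\end{proof}

Theorem~\ref{thm:initial} follows from the next lemma.

\begin{lemma}\label{la:meet}
If $G^\CP$ is connected and $a,b$ are free in $\CP$, then $\cl_\CP(a)\cap\cl_\CP(b)$ contains a vertex that is free in $\CP$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:initial}]
If $\rho(v)$ were a singleton, then $\pi_\CP\rho(v)=\rho(v)$, and $v$ would be isolated in $G^\CP$. So all vertices of $W_0$ are free, and there is a sink component. If $a$ lies in a sink component, then all free vertices of $\cl_\CP(a)$ lie in the same component. By Lemma~\ref{la:meet}, any two sink components intersect.
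\end{proof}

The rest of this section proves Lemma~\ref{la:meet}. We first analyze how two projections interact, then glue copies of $H$ along trees, and finally construct a pattern.

\subsection{Interaction between Two Projections}

Let $\CQ,\CQ'$ be settled partitions with projections $\alpha,\beta$. The proof of the first lemma uses the sampling idea behind Haussler's packing bound \cite{Haussler95}.

\begin{lemma}\label{la:no-cycle}
If $z=\alpha z'$ and $z'=\beta z$, then $z=z'$.
\end{lemma}

\begin{proof}
Suppose that $D\coloneqq|\Delta(z,z')|\ge1$. In this proof, types are $\{W\}$-types. For every $S\subseteq W$, fix an orientation as in Theorem~\ref{thm:vc}\ref{vc:orient} for the traces of the rows of $A$ on $S$. Write $x\to_Sy$ if the traces of $x$ and $y$ differ in exactly one element and their edge is oriented towards the trace of $y$.

Let $S$ contain each vertex independently with probability $1/D$. Independently, choose $(x,x')$ uniformly from the type of $(z,z')$. Then $|\Delta(x,x')|=D$ by Fact~\ref{fact:wl}, and so
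\begin{equation}\label{eq:lower}
\Pr[x\to_Sx']+\Pr[x'\to_Sx]=\Pr\big[|S\cap\Delta(x,x')|=1\big]=(1-1/D)^{D-1}>\tfrac13.
\end{equation}

Let $Y\coloneqq[z']_\CQ$. As $z$ is a singleton of $\CQ$, all pairs $(z,y)$ with $y\in Y$ have the same $\CQ$-type, and hence the type of $(z,z')$. For $w\in W$, let $p_w$ be the fraction of $y\in Y$ with $w\in\Delta(z,y)$. Then $\sum_wp_w=D$, and $p_w\le\eps$ because $z=\maj(Y)$. For independent uniform $y,y'\in Y$, the expected size of $\Delta(z,y)\cap\Delta(z,y')$ is therefore $\sum_wp_w^2\le\eps D$. So there are $y_1,\dots,y_h\in Y$ with
\[\sum_{i\ne j}|\Delta(z,y_i)\cap\Delta(z,y_j)|\le h^2\eps D\le D.\]

Choose $(x_0,x_1,\dots,x_h)$ uniformly from the type of $(z,y_1,\dots,y_h)$, independently of $S$, and let $\Delta_i\coloneqq\Delta(x_0,x_i)$. By Fact~\ref{fact:wl}, each pair $(x_0,x_i)$ is distributed like $(x,x')$, and $\sum_{i\ne j}|\Delta_i\cap\Delta_j|\le D$. If $x_0\to_Sx_i$, then $S\cap\Delta_i$ consists of a single element. By the bound on the out-degree, at most $d$ different elements arise in this way. Hence
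\[|\{i\in[h]\mid x_0\to_Sx_i\}|\le d+\sum_{i\ne j}|S\cap\Delta_i\cap\Delta_j|.\]
Taking expectations gives $h\Pr[x\to_Sx']\le d+1$, that is, $\Pr[x\to_Sx']\le\frac17$. The pair $(x',x)$ is uniform in the type of $(z',z)$, so the same argument with $\CQ'$ gives $\Pr[x'\to_Sx]\le\frac17$. This contradicts \eqref{eq:lower}.
\end{proof}

\begin{lemma}\label{la:converge}
For every $x\in W$, the sequence $\alpha x,\beta\alpha x,\alpha\beta\alpha x,\dots$ is eventually constant. Its limit is a singleton of both $\CQ$ and $\CQ'$.
\end{lemma}

\begin{proof}
Denote the sequence by $x_1,x_2,\dots$. Let $i\ge1$, and consider the partition whose projection produces $x_i$ and $x_{i+2}$. Both vertices are singletons of it, so each of their rows has the same Hamming distance to all rows in the class $Y$ of $x_{i+1}$. The row of $x_{i+2}=\maj(Y)$ is the unique $0/1$-vector of minimum average distance to the rows of $Y$. Thus $|\Delta(x_{i+1},x_{i+2})|<|\Delta(x_i,x_{i+1})|$ unless $x_{i+2}=x_i$. So $x_{i+2}=x_i$ for some $i$. By Lemma~\ref{la:no-cycle} we have $x_i=x_{i+1}$, and this vertex is fixed by $\alpha$ and $\beta$.
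\end{proof}

\subsection{Gluing along Trees}

Let $T$ be a finite tree in which every edge is labeled by the projection of some settled partition. For nodes $p,q$, let $\tau_{p,q}\colon W\to W$ apply the labels along the path from $p$ to $q$ in order. Lemma~\ref{la:proj}\ref{proj:adj} gives $A(\tau_{p,q}x,y)=A(x,\tau_{q,p}y)$. Hence
\[A_T\big((x,p),(y,q)\big)\coloneqq A(\tau_{p,q}x,y)\]
is a symmetric matrix on $W\times V(T)$.

A symmetric $0/1$-matrix $M$, possibly infinite, is \emph{locally realized} if for all indices $\xi_1,\dots,\xi_m$ with $m\le s^2$ there are $y_1,\dots,y_m\in W$ with $M(\xi_i,\xi_j)=A(y_i,y_j)$ for all $i,j$.

\begin{lemma}\label{la:tree}
The matrix $A_T$ is locally realized.
\end{lemma}

\begin{proof}
We use induction on $|V(T)|$, the case of one node being trivial. Let $\xi_i=(x_i,p_i)$. Let $p$ be a leaf with neighbor $q$, let $\pi_\CQ$ be the label of the edge $pq$, and let $I\coloneqq\{i\mid p_i=p\}$. Choose $(x_i')_{i\in I}$ uniformly from the $\CQ$-type of $(x_i)_{i\in I}$, which is possible as $|I|\le s^2\le k$. Replace $\xi_i$ by $(x_i',q)$ for all $i\in I$.

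This does not change the entries with both indices in $I$, or with both outside $I$. Let $i\in I$ and $j\notin I$, and put $w_j\coloneqq\tau_{p_j,q}x_j$. The old entry is $A(\pi_\CQ x_i,w_j)$ and the new entry is $A(x_i',w_j)$. Since $x_i'$ is uniform in the $\eps$-unanimous set $[x_i]_\CQ$, they differ with probability at most $\eps$. As $s^4\eps<1$, some choice preserves all entries. Now apply the induction hypothesis to $T-p$.
\end{proof}

Each step of this induction preserves the entries exactly. So errors do not accumulate, however large $T$ is.

\subsection{Constructing a Pattern}

\begin{proof}[Proof of Lemma~\ref{la:meet}]
Suppose that all vertices of $\cl_\CP(a)\cap\cl_\CP(b)$ are singletons of $\CP$. We show that $\CF$ admits a pattern, which is a contradiction.

Let $\pi,\alpha,\beta$ be the projections of $\CP,\CP^a,\CP^b$. By Lemma~\ref{la:proj}\ref{proj:abs}, every product of these maps that contains $\pi$ equals $\pi$. If we apply $\alpha$ and $\beta$ alternately to a vertex $x$, starting with either one, then by Lemma~\ref{la:converge} we reach some $z\in\cl_\CP(a)\cap\cl_\CP(b)$. It satisfies $z=\pi z=\pi x$. Since $W$ is finite, there is an $\ell\ge1$ such that every alternating product of $\alpha$ and $\beta$ with at least $\ell$ factors equals $\pi$.

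Let $L\coloneqq(s^2+5)\ell$. Consider the path $0,1,\dots,L+1$ in which the edge from $p$ to $p+1$ has label $\alpha$ for even $p$ and label $\beta$ for odd $p$. Then $\tau_{p,p'}=\pi$ whenever $|p-p'|\ge\ell$. Let $U\coloneqq W\times[L]$, and call $p$ the \emph{position} of $(x,p)\in U$. For $u=(x,p)$ and $u'=(x',p')$ we define four symmetric matrices on $U$:
\begin{align*}
I(u,u')&\coloneqq A(\tau_{p,p'}x,x'),& R(u,u')&\coloneqq A(\tau_{p,0}x,\tau_{p',0}x'),\\
N(u,u')&\coloneqq A(\pi x,x'),& C(u,u')&\coloneqq A(\tau_{p,L+1}x,\tau_{p',L+1}x').
\end{align*}
At the pair $(u,u')$ we have
\begin{equation}\label{eq:far}
I=N\text{ if }|p-p'|\ge\ell,\qquad R=N\text{ if }\max(p,p')\ge\ell,\qquad C=N\text{ if }\min(p,p')\le L+1-\ell.
\end{equation}
We arrange copies of $U$ in an infinite grid. Define the matrix $M$ on $U\times\{0,1,2,\dots\}^2$ by
\[M\big((u,i,j),(u',i',j')\big)\coloneqq\begin{cases}
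I(u,u')&\text{if }i=i'\text{ and }j=j',\\
R(u,u')&\text{if }i=i'\text{ and }j\ne j',\\
C(u,u')&\text{if }i\ne i'\text{ and }j=j',\\
N(u,u')&\text{if }i\ne i'\text{ and }j\ne j'.
\end{cases}\]

\begin{claim}\label{cl:grid}
The matrix $M$ is locally realized.
\end{claim}
\begin{proof}
Take at most $s^2$ indices. By the choice of $L$, there is an integer $p_0$ with $0\le p_0\le L+1-\ell$ such that none of their positions lies strictly between $p_0$ and $p_0+\ell$. Call an index \emph{left} if its position is at most $p_0$, and \emph{right} otherwise.

We build a tree $T$. Its root is joined by edges with label $\pi$ to a node $\mathsf r_i$ for each $i$ that occurs, and to a node $\mathsf c_j$ for each $j$ that occurs. For each pair $(i,j)$ that occurs, attach a copy of the labeled path $0,\dots,p_0$ by identifying $0$ with $\mathsf r_i$. Also attach a copy of the labeled path $p_0+\ell,\dots,L+1$ by identifying $L+1$ with $\mathsf c_j$. Send the index $((x,p),i,j)$ to the vertex $x$ at the copy of $p$ that belongs to $(i,j)$.

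We check that $A_T$ agrees with $M$. For a left and a right index, the path in $T$ passes through the root, so $A_T$ has the value $N$. By \eqref{eq:far}, so does $M$. The same holds for two left indices with $i\ne i'$, because $C=N$ for left indices. For two left indices with $i=i'$, the value of $A_T$ is $R$ if $j\ne j'$, since the path passes through $\mathsf r_i$, and it is $I$ if $j=j'$. The case of two right indices is symmetric. The claim now follows from Lemma~\ref{la:tree}.
\end{proof}

Let $K$ be the graph on $U$ in which distinct $u,u'$ are adjacent if $I(u,u')\ne N(u,u')$. Call $u$ \emph{row-active} if $R(u,u')\ne N(u,u')$ for some $u'\in U$, possibly $u'=u$. Define \emph{column-active} in the same way, using $C$.

\begin{claim}\label{cl:path}
The graph $K$ has a path from a row-active vertex to a column-active vertex.
\end{claim}
\begin{proof}
Consider the graph on $W$ in which distinct $x,y$ are adjacent if $A(x,y)\ne A(\pi x,y)$. Since $G^\CP$ is connected, $W_0$ lies in a single component $Z$ of this graph. As $a$ is free, we have $\pi a\ne a$. By Lemma~\ref{la:completion}\ref{comp:real}, there is a $w_a\in W_0$ with $A(a,w_a)\ne A(\pi a,w_a)$. In particular $a\in Z$. In the same way we obtain $w_b$, and $b\in Z$.

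Each set $Z\times\{p\}$ is connected in $K$. Since $\alpha a=a$ and $\beta b=b$, the vertex $(a,p)$ is adjacent to $(w_a,p+1)$ for even $p<L$, and $(b,p)$ is adjacent to $(w_b,p+1)$ for odd $p<L$. So $Z\times[L]$ is connected. Moreover,
\[R\big((a,1),(w_a,1)\big)=A(\alpha a,\alpha w_a)=A(a,w_a)\ne A(\pi a,w_a),\]
so $(a,1)$ is row-active. Likewise, $(a,L)$ or $(b,L)$ is column-active.
\end{proof}

Let $u_1,\dots,u_r$ be a shortest path as in Claim~\ref{cl:path}. It is induced in $K$, its only row-active vertex is $u_1$, and its only column-active vertex is $u_r$. By \eqref{eq:far}, row-active vertices have position less than $\ell$, column-active vertices have position greater than $L+1-\ell$, and an edge of $K$ changes the position by less than $\ell$. Hence $r\ge4$, and no vertex is both row-active and column-active.

We define a pattern $\Fp$ with this value of $r$. If $R(u_1,u_1)\ne N(u_1,u_1)$, the left end type is clique. Otherwise it is star, and we choose $u_0$ with $R(u_0,u_1)\ne N(u_0,u_1)$. The right end type, and $u_{r+1}$ if needed, are defined in the same way from $C$ and $u_r$. For non-empty layers $p,p'$ we put $f(p,p')\coloneqq N(u_p,u_{p'})$. The other values of $f$ are irrelevant.

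Let $B$ be the infinite complete bipartite graph with both sides indexed by the positive integers. We represent the vertex in layer $p\in[r]$ on the path of the edge $ij$ by $(u_p,i,j)$. We represent the left hub $i$ by $(u_0,i,0)$ and the right hub $j$ by $(u_{r+1},0,j)$, if these hubs exist. For two distinct representatives, $M$ differs from $N$ exactly in the following cases.
\begin{itemize}
\item They agree in both grid coordinates and are consecutive on a path. This holds because $u_1,\dots,u_r$ is induced in $K$.
\item They agree only in the first coordinate, and they are a left hub and a vertex of layer $1$ (star), or two vertices of layer $1$ (clique). This holds because $u_2,\dots,u_{r+1}$ are not row-active.
\item They agree only in the second coordinate and satisfy the symmetric condition at the right end.
\end{itemize}
These pairs are the edges of $C_\Fp(B)$. So, off the diagonal, $M$ restricted to the representatives is the adjacency matrix of $\widetilde C_\Fp(B)$.

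Next, any two distinct vertices $v,v'$ of $\widetilde C_\Fp(B)$ are \emph{separated}, meaning that some third vertex is adjacent to exactly one of them. If the rows of $f$ for their layers differ at a non-empty layer $p$, take a vertex of layer $p$ whose indices in $B$ do not occur in $v$ or $v'$. Otherwise, take a vertex that separates them in $C_\Fp(B)$. Such a vertex exists. If $v$ is a hub, use a neighbor of $v$ on a path that avoids $v'$ and its neighbors. If $v,v'$ lie on the same path, use $r\ge4$. If they lie on different paths, use a neighbor of $v$ on its path, where we name the vertices so that $v$ is in layer $1$ or $r$ if one of the two is.

Finally, take at most $s$ vertices of $\widetilde C_\Fp(B)$, together with a separating vertex for each pair. These are at most $s^2$ vertices, so Claim~\ref{cl:grid} maps them to $W$ preserving all entries of $M$. The separating vertices force the images of the original vertices to be distinct. Since $H$ is $\CF$-free, the original vertices do not induce a member of $\CF$. So $\CF$ admits $\Fp$.
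\end{proof}

\section{Group-Theoretic Tools}\label{sec:groups}

\subsection{Basics}

Permutations act on the right and groups are given by generators. We use the standard polynomial-time algorithms for permutation groups \cite{Seress03}. For $\Gamma\le\Sym(\Omega)$ and a $\Gamma$-invariant set $S$, we write $\Gamma[S]$ for the induced group on $S$ and $\Gamma_{(S)}$ for the pointwise stabilizer. A \emph{coset of bijections} $\Omega\to\Omega'$ is the empty set or a set $\Gamma\theta$, where $\Gamma\le\Sym(\Omega)$ and $\theta\colon\Omega\to\Omega'$ is a bijection.

By Jordan's theorem \cite[Theorem 14.12]{Isaacs76}, there is a constant $j(t)$ such that every finite group of orthogonal maps in dimension at most $t$ has an abelian normal subgroup of index at most $j(t)$. Let $\CG$ be the class of finite groups whose non-abelian composition factors have order at most $j(t)$. It contains these orthogonal groups, and it is closed under subgroups, quotients and extensions. A coset of bijections is a \emph{$\CG$-coset} if it is empty or its group lies in $\CG$.

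\begin{theorem}[\cite{BabaiCP82,Luks82}, see also \cite{Luks93}]\label{thm:luks}
There is a constant $c$ such that every primitive permutation group of degree $b$ in $\CG$ has order at most $b^c$. The intersection of a $\CG$-coset with an arbitrary coset of bijections can be computed in polynomial time.
\end{theorem}

In particular, given an action of a $\CG$-coset on explicitly listed colored sets, we can compute its color-preserving elements in polynomial time.

\subsection{Sets of Cosets}

The next lemma is in the spirit of Miller's algorithm for hypergraphs \cite{Miller83} and of the algorithm of Schweitzer and Wiebking for sets of labeling cosets \cite{SchweitzerW19}. We prove the form we need by Luks's recursion.

\begin{lemma}\label{la:cosets}
Let $\Theta\le\Gamma\le\Sym(\Omega)$ with $\Gamma\in\CG$, and let $J,J'$ be sets of $m$ right cosets of $\Theta$ in $\Gamma$. Then $\{\gamma\in\Gamma\mid J\gamma=J'\}$ can be computed in time polynomial in $|\Omega|$ and $m$.
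\end{lemma}

\begin{proof}
Let $n\coloneqq|\Omega|$. An instance can be solved directly if $m\le1$. It can also be solved directly if $|\Gamma:\Theta|\le n^c$, by listing all cosets and applying Theorem~\ref{thm:luks}. The \emph{weight} of an instance is $(m-1)^2$.

We first describe how to \emph{split} an instance at a group $\Sigma$ with $\Theta\le\Sigma\le\Gamma$. Let $\Sigma x_1,\dots,\Sigma x_p$ be the cosets that contain a member of $J$, and let $J_i$ be the set of members of $J$ inside $\Sigma x_i$. Define $x'_j$ and $J'_j$ likewise. If there are not exactly $p$ of these, the answer is empty. The \emph{upper instance}, for the pair $(\Gamma,\Sigma)$, consists of $\{\Sigma x_i\mid i\in[p]\}$ and $\{\Sigma x'_j\mid j\in[p]\}$. The \emph{lower instances}, for the pair $(\Sigma,\Theta)$, consist of $J_ix_i^{-1}$ and $J'_j(x'_j)^{-1}$, for all $i,j$ with $|J_i|=|J'_j|$. Their total weight, together with the upper instance, is at most
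\begin{equation}\label{eq:weight}
(p-1)^2+\sum_{i,j}(|J_i|-1)(|J'_j|-1)=(p-1)^2+(m-p)^2\le(m-1)^2.
\end{equation}

The lower instances give the cosets $T_{ij}\coloneqq\{\gamma\in\Gamma\mid J_i\gamma=J'_j\}$. Consider all permutations of $[p]\times\Omega$ of the form $(i,\omega)\mapsto(\sigma(i),\omega^{\gamma_i})$ with $\sigma\in\Sym([p])$ and $\gamma_i\in T_{i\sigma(i)}$. They form the empty set or a coset of a direct product of wreath products, which can be written down from the $T_{ij}$. A solution $\gamma$ of the upper instance acts on $[p]\times\Omega$ by $(i,\omega)\mapsto(j,\omega^\gamma)$, where $\Sigma x_i\gamma=\Sigma x'_j$. These maps form a $\CG$-coset. The intersection of the two cosets gives the solution of the original instance, and Theorem~\ref{thm:luks} computes it.

The recursion maintains a \emph{window}, that is, a $\Gamma$-invariant set $S$ with $\Gamma[\Omega\setminus S]=\Theta[\Omega\setminus S]$. Initially $S=\Omega$. If $|S|\le1$, then $\Gamma=\Theta$ and $m\le1$. Otherwise there are two cases.

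\emph{$\Gamma$ is intransitive on $S$.} Partition $S$ into non-empty invariant sets $S_1,S_2$, and split at $\Sigma\coloneqq\Theta\Gamma_{(\Omega\setminus S_1)}$. The lower instances have the window $S_1$. Both $\Gamma$ and $\Sigma$ contain $\Gamma_{(\Omega\setminus S_1)}$. So we may solve the upper instance in $\Gamma[\Omega\setminus S_1]$, where it has the window $S_2$, and take the preimage.

\emph{$\Gamma$ is transitive on $S$.} Choose a system of $b\ge2$ blocks of $S$ on which $\Gamma$ acts primitively. The kernel $\Psi$ of this action has index at most $b^c$. Split at $\Theta\Psi$, and solve the upper instance directly. The map $\Theta x\mapsto\Theta x\cap\Psi$ is a $\Psi$-equivariant bijection from the cosets of $\Theta$ in $\Theta\Psi$ to those of $\Theta\cap\Psi$ in $\Psi$. By treating the cosets of $\Psi$ in $\Theta\Psi$ separately, each lower instance thus reduces to at most $b^c$ instances of the same weight for $(\Psi,\Theta\cap\Psi)$. Split each of these at $\Sigma\coloneqq(\Theta\cap\Psi)\Psi_{(\Omega\setminus S)}$. Since $\Psi[\Omega\setminus S]\le\Theta[\Omega\setminus S]$, we have
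\[|\Psi:\Sigma|=\big|\Psi[\Omega\setminus S]:(\Theta\cap\Psi)[\Omega\setminus S]\big|\le|\Theta:\Theta\cap\Psi|\le b^c.\]
So the upper instances are again solved directly. We recurse on the lower instances. They have the window $S$, and all orbits of $\Sigma$ on $S$ have size at most $|S|/b$.

A transitive step is followed by an intransitive one, so the recursion has depth at most $2n$. Give an instance the potential $(m-1)^2o^c$, where $o$ is the size of the largest orbit in its window. By \eqref{eq:weight}, in both cases the potentials of the recursive calls add up to at most the potential of the caller. So each level has at most $m^2n^c$ instances with at least two cosets, and each of them needs polynomial time outside its recursive calls.
\end{proof}

We apply the lemma to two kinds of \emph{objects} over a set $\Omega$. A \emph{name} is a multiset of tuples of bounded length whose entries are elements of $\Omega$ or integers. A \emph{coset object} is a pair consisting of a permutation group $\Theta\le\Sym(\Omega_0)$, marked with an identifier, and a coset $\Theta\theta$ of bijections $\Omega_0\to\Omega$. A bijection $\gamma\colon\Omega\to\Omega'$ acts on names entrywise, fixing the integers, and it maps $\Theta\theta$ to $\Theta\theta\gamma$.

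\begin{corollary}\label{cor:objects}
Given a $\CG$-coset $\Lambda$ of bijections $\Omega\to\Omega'$ and multisets of objects over $\Omega$ and over $\Omega'$, one can compute in polynomial time the $\CG$-coset of all $\gamma\in\Lambda$ that map the first multiset to the second.
\end{corollary}

\begin{proof}
After applying the inverse of one element of $\Lambda$ to the second multiset, we may assume that $\Lambda=\Gamma$ is a group. The elements of $\Gamma$ that map one given object to another can be computed by Theorem~\ref{thm:luks}. For names, use the action on tuples colored by their multiplicities. For coset objects $\Theta\theta,\Theta\theta'$ with the same identifier, intersect $\Gamma$ with $\theta^{-1}\Theta\theta'$. So we can sort the objects by $\Gamma$-orbit and multiplicity, and identify the objects in each orbit with right cosets of a stabilizer. Apply Lemma~\ref{la:cosets} to each sort, and intersect the results.
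\end{proof}

\subsection{A Bounding Coset for the Flip}

The construction in Corollary~\ref{cor:flip} is invariant, so every isomorphism $G\to G'$ induces a bijection $Q_G\to Q_{G'}$. After fixing the image of one vertex, we can confine these bijections to a $\CG$-coset. As in \cite{Neuen22}, we carry a coset through the refinement steps.

\begin{theorem}\label{thm:bounding}
Let $G,G'$ be $\CF$-free graphs with at least two vertices, and let $v\in V(G)$ and $v'\in V(G')$. One can compute in polynomial time a $\CG$-coset of bijections $Q_G\to Q_{G'}$ that contains the bijection induced by every isomorphism $\varphi\colon G\to G'$ with $\varphi(v)=v'$.
\end{theorem}

\begin{proof}
We run the same invariant computation on $(G,v)$ and $(G',v')$, and collect its intermediate results, called \emph{items}, in sets $\Omega$ and $\Omega'$. Items are added in batches, and items of different batches are regarded as distinct. Every $\varphi$ as in the statement induces a bijection $\Omega\to\Omega'$. We maintain a $\CG$-coset $\Lambda$ that contains all these bijections and respects the batches. Initially there are no items. If the two runs ever differ in the size of the completion or the length of a loop, we return the empty set. We use two rules to add a batch.

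\emph{Rule 1.} The new items have pairwise distinct, invariantly defined names over the old items. By Corollary~\ref{cor:objects}, we restrict $\Lambda$ to the elements that map the set of names of the first run to that of the second. Each remaining element extends uniquely to the new items. The new group is isomorphic to a subgroup of the old one.

\emph{Rule 2.} Some old items $\omega$ carry disjoint sets $P_\omega$ of new items. Each $P_\omega$ has an invariantly defined Gram matrix that represents its members as distinct vectors spanning a space of dimension at most $t$. We can list all isometries between two such sets, that is, all bijections preserving the Gram matrices, by trying all images of a basis. By Theorem~\ref{thm:luks}, we restrict $\Lambda$ to those $\gamma$ for which $P_\omega$ and $P_{\omega^\gamma}$ are isometric for all $\omega$. We then extend each $\gamma$ by all choices of such isometries. The kernel of the restriction to the old items is a direct product of finite orthogonal groups of dimension at most $t$. So we again obtain a $\CG$-coset, and generators for it are immediate.

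Suppose that the classes of a partition $\CP$ are items. We show how to add the classes of $\settle(\CP)$. The color classes of each round of $k$-WL are added by Rule 1. An initial class is named by the classes of the entries of its tuples, together with an integer that encodes the equalities and the values of $A$. A later class is named by the multiset from the refinement step, with the previous class prepended to each of its tuples. The resulting vertex classes are named by the classes of the constant tuples. Next, we add the mixed pairs by Rule 1. We add their fibers by Rule 2, using Lemma~\ref{la:spectral}. Finally, a class of the common refinement is named by the old class and the fibers that contain it. Repeating these steps gives $\settle(\CP)$.

Now suppose that, in addition, the vertices of a set $R$ are items. Then we can add the classes of $\CP^a$ for all $a\in R$ in parallel. For each $a$, we start with a separate copy of $\CP$ in which $a$ is individualized, naming $\{a\}$ by $(a)$ and a non-empty class $Y\setminus\{a\}$ by $(a,Y)$. We then proceed as above. To keep the copies in step, we always perform $|W|$ iterations of $\settle$, each with $|W|^k$ rounds of $k$-WL. Names that belong to different copies are distinct, because they mention different items.

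We now follow the proof of Corollary~\ref{cor:flip}. We add the single item $W$ and then the classes of $\CP_0$. Suppose that the classes of $\CP_i$ have been added and that $G^{\CP_i}$ is connected. Let $R_0\coloneqq\{\rho(v)\}$, and let $R_{j+1}$ be the set of vertices in $\bigcup_{a\in R_j}\cl_{\CP_i}(a)$ that are free in $\CP_i$. We add $\rho(v)$ with a constant name, which is invariant because $\varphi(v)=v'$. Given $R_j$, we add the classes of all $\CP_i^a$ with $a\in R_j$. We then add each $z\in R_{j+1}$, named by the non-empty set of those classes just added that equal $\{z\}$. By Theorem~\ref{thm:initial}, the initial set $X_i$ is contained in $R_{|W|}$. So Rule 1 adds the classes obtained from $\CP_i$ by individualizing $X_i$, and we continue with $\CP_{i+1}=\CP_i^{X_i}$.

There are polynomially many batches, each of polynomial size. We output the restriction of $\Lambda$ to the classes of the last partition.
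\end{proof}

\section{Isomorphism Test for Classes without a Pattern}\label{sec:algorithm}

Together with Lemma~\ref{la:hard}, the next theorem proves Theorems~\ref{thm:criterion} and~\ref{thm:dichotomy}.

\begin{theorem}\label{thm:algorithm}
If the finite set $\CF$ admits no pattern, then isomorphism of $\CF$-free graphs can be decided in polynomial time.
\end{theorem}

\begin{proof}
Let $G,G'$ be non-empty $\CF$-free graphs. We build a rooted tree for $G$ whose nodes are vertex sets. The root is $V(G)$, and the sets of size one are the leaves. For every other node $Z$, let $(Q_Z,q_Z,f_Z)$ be the output of Corollary~\ref{cor:flip} on $G[Z]$. The children of $Z$ are the components of the flip of $G[Z]$ by $(q_Z,f_Z)$. So if $u,w$ lie in different children of $Z$, then
\begin{equation}\label{eq:across}
uw\in E(G)\iff f_Z(q_Z(u),q_Z(w))=1.
\end{equation}
The tree is isomorphism-invariant and has fewer than $2|V(G)|$ nodes. We build the tree of $G'$ in the same way.

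For a node $Z$ with proper ancestors $Z_0,\dots,Z_{j-1}$, let $\Omega_Z$ be the disjoint union of $Q_{Z_0},\dots,Q_{Z_{j-1}}$. Each $v\in Z$ has the \emph{label} $(q_{Z_0}(v),\dots,q_{Z_{j-1}}(v))$. Let $Z,Z'$ be nodes of the same depth, each from either tree. A bijection $\gamma\colon\Omega_Z\to\Omega_{Z'}$ is \emph{extendable} if there is an isomorphism $\varphi$ between the subgraphs induced by $Z$ and $Z'$ such that $\gamma$ maps the label of $v$ to the label of $\varphi(v)$ for all $v\in Z$. It is \emph{global} if it is induced by an isomorphism $G\to G'$ that maps $Z$ to $Z'$.

For each depth, from the bottom up, we compute cosets of bijections $\Phi(Z,Z')$ for all pairs of nodes of that depth, such that
\begin{enumerate}[label=(\roman*)]
\item\label{inv:1} every element of $\Phi(Z,Z')$ is extendable,
\item\label{inv:2} $\Phi(Z,Z')$ contains every global bijection $\Omega_Z\to\Omega_{Z'}$, and
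\item\label{inv:3} the system contains the identities and is closed under inverses and composition.
\end{enumerate}
For the two roots, the sets $\Omega_Z$ are empty. By \ref{inv:1} and \ref{inv:2}, we have $G\cong G'$ if and only if their coset contains the empty map.

It suffices to compute, for each pair, polynomially many cosets whose union satisfies \ref{inv:1} and \ref{inv:2}. Indeed, extendable maps are closed under inverses and composition, so we may pass to the system that these cosets generate. To compute it, represent each coset $\Gamma\theta$ by $\theta$ and the maps $\gamma\theta$ for the generators $\gamma$ of $\Gamma$. View these maps as edges between nodes, and choose a spanning tree and a base node in each component. The fundamental cycles generate the group at the base node, and the tree paths give all other cosets.

So let $Z$ be a node for $G$ and $Z'$ a node for $G'$, both of depth $j$. If exactly one of them is a leaf, there is no global bijection. If both are leaves, we take the coset of all bijections that map the label of the one vertex to the label of the other.

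Suppose that neither is a leaf. Let $Z_0,\dots,Z_j=Z$ and $Z'_0,\dots,Z'_j=Z'$ be the paths from the roots. Fix $v\in Z$, and do the following for every $v'\in Z'$. Apply Theorem~\ref{thm:bounding} to $(G[Z_i],v)$ and $(G'[Z'_i],v')$ for $0\le i\le j$. The direct product $\Lambda$ of the results is a $\CG$-coset of bijections $\Omega_Z\uplus Q_Z\to\Omega_{Z'}\uplus Q_{Z'}$. Note that $\Omega_Y=\Omega_Z\uplus Q_Z$ for every child $Y$ of $Z$. We compute the coset of all $\gamma\in\Lambda$ such that
\begin{enumerate}[label=(\alph*)]
\item\label{c:flip} $\gamma$ carries $f_Z$ to $f_{Z'}$, and
\item\label{c:children} there is a bijection $\sigma$ from the children of $Z$ to the children of $Z'$ with $\gamma\in\Phi(Y,\sigma(Y))$ for all $Y$,
\end{enumerate}
and restrict it to $\Omega_Z$.

Condition \ref{c:flip} is handled by Theorem~\ref{thm:luks}. For \ref{c:children}, observe that $\Phi(Y,Y')\ne\emptyset$ defines an equivalence relation on the nodes of depth $j+1$, by \ref{inv:3}. Choose a representative in each class. To a node $Y$ with representative $Y_0$, assign the coset object $\Phi(Y_0,Y)$, with group $\Phi(Y_0,Y_0)$ and identifier $Y_0$. By \ref{inv:3}, $\gamma$ maps the object of $Y$ to that of $Y'$ if and only if $\gamma\in\Phi(Y,Y')$. So \ref{c:children} is handled by Corollary~\ref{cor:objects}.

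Suppose that $\gamma$ satisfies both conditions. By \ref{inv:1} at depth $j+1$, each child $Y$ has an isomorphism to $\sigma(Y)$ that changes the labels according to $\gamma$. By \eqref{eq:across} and \ref{c:flip}, the union of these maps is an isomorphism $G[Z]\to G'[Z']$. So the restriction of $\gamma$ to $\Omega_Z$ is extendable, which proves \ref{inv:1}. Conversely, let $\varphi\colon G\to G'$ be an isomorphism with $\varphi(Z)=Z'$. For $v'=\varphi(v)$, the bijection it induces lies in $\Lambda$ and satisfies \ref{c:flip}. It satisfies \ref{c:children} by \ref{inv:2} at depth $j+1$. This proves \ref{inv:2}.

We perform one polynomial-time computation for each triple $(Z,Z',v')$, so the total running time is polynomial.
\end{proof}

We finish with two applications of the criterion. The first extends the dichotomy of \cite{OtachiS13} from subgraphs to induced subgraphs in sparse classes.

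\begin{corollary}
Let $\CF$ be a finite set that contains a complete graph and a complete bipartite graph. Isomorphism of $\CF$-free graphs is solvable in polynomial time if $\CF$ contains a forest in which every component has at most one vertex of degree greater than two. Otherwise it is GI-complete.
\end{corollary}

\begin{proof}
By Ramsey's theorem, $\CF$-free graphs have no large complete bipartite subgraph. So an admitted pattern has two star ends, and $f=0$ on its non-empty layers. The crossings of such a pattern contain every forest as in the statement as an induced subgraph. If $r$ exceeds the order of all graphs in $\CF$, they contain no other member of $\CF$.
\end{proof}

Let $P_7$ be the path on seven vertices, and let $S_{i,j,l}$ be the subdivided claw with legs of lengths $i,j,l$. The following two cases were left open in \cite{BonamyBDJPP21}.

\begin{corollary}
Isomorphism of $\{K_3,P_7\}$-free graphs and of $\{K_3,S_{1,2,3}\}$-free graphs can be decided in polynomial time.
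\end{corollary}

\begin{proof}
Consider a pattern whose flipped crossings are triangle-free. We show that they contain both $P_7$ and $S_{1,2,3}$ as induced subgraphs. We have $f(p,p)=0$ for all non-empty layers $p$, and so both ends are stars. Also $f(0,2)=f(1,3)=0$, since every vertex in layer $1$ or $2$ has neighbors in both adjacent layers. So the layers $0,1,2,3$ induce a bipartite graph.

Suppose that $f(p-1,p)\ne f(p,p+1)$ for some $p\in\{1,2\}$. Three paths with distinct hubs give vertices $a_i,b_i,c_i$ for $i\in[3]$, with $b_i$ in layer $p$, whose only edges are $a_ib_i$ and $b_ic_j$ for $i\ne j$. Deleting $c_3$ leaves $S_{1,3,3}$, which contains both graphs.

Otherwise $f(0,1)=f(1,2)=f(2,3)$. Both $P_7$ and $S_{1,2,3}$ are isomorphic to their bipartite complements, so we may assume that this value is $0$. If $f(0,3)=0$, a hub and three of its paths give $S_{3,3,3}$. If $f(0,3)=1$, take a vertex of layer $3$, together with the vertices in layers $0,1,2$ of three other paths with distinct hubs. They again induce $S_{3,3,3}$.
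\end{proof}

\section{Conclusion}

We proved that every graph class defined by finitely many forbidden induced subgraphs has an isomorphism problem that is polynomial-time solvable or GI-complete. The main step is combinatorial: if the closure graph has two sink components while the flipped graph is connected, then the class contains all flipped crossings of some pattern.

Whether $\CF$ admits a given pattern can be checked on a single crossing, but we have no bound on the length $r$ of the patterns that must be considered. Is it decidable, given $\CF$, whether $\CF$ admits a pattern? For the other four pairs listed in \cite{BonamyBDJPP21}, Theorem~\ref{thm:dichotomy} establishes the dichotomy, but we have not determined which alternative holds.

Finally, the degree of our polynomial depends on $\CF$. It would be interesting to know whether it can be made an absolute constant.

\end{document}
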